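\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Op}{Op}
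\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dep}{dep}
\DeclareMathOperator{\En}{En}

\title{The Liouville component of quantum limits for rank one symmetric spaces of the noncompact type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The weak$^*$ limits of the Wigner distributions of Laplace eigenfunctions on a compact negatively curved manifold are conjectured to equal the Liouville measure. We prove that on every compact quotient of a rank one symmetric space $X$ of noncompact type, each such limit dominates $c_X$ times the Liouville measure, where $c_X>0$ depends only on $X$. This covers real, complex, quaternionic and octonionic hyperbolic manifolds, arithmetic or not. We also show that the singular part of a limit, away from compact totally geodesic submanifolds, weighs no more than its Liouville part.\\

\textit{2020 Mathematics Subject Classification:} Primary 58J51; Secondary 53C35, 37A17, 42B10.\\

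\textit{Key words and phrases:} Wigner distributions, Patterson--Sullivan distributions, quantum unique ergodicity, rank one symmetric spaces, uncertainty principle.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we show that high frequency eigenfunctions on a compact quotient of a rank one symmetric space always spread a fixed proportion of their mass uniformly over phase space. We begin with the question from quantum ergodicity that this addresses.

A normalized Laplace eigenfunction $\varphi$ on a compact Riemannian manifold has a \emph{Wigner distribution} $a\mapsto\langle\Op(a)\varphi,\varphi\rangle$ on the unit sphere bundle. The weak$^*$ limits of these distributions, as the eigenvalue tends to infinity, are called \emph{quantum limits}. They are probability measures invariant under the geodesic flow. Rudnick and Sarnak \cite{RS} conjectured that in negative curvature the Liouville probability measure $\mu_L$ is the only one. The Patterson--Sullivan distributions of Anantharaman and Zelditch \cite{AZ}, which Hilgert and Schr\"oder \cite{HS} extended to all rank one spaces, have the same limits and were proposed as a tool for determining them.

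For Hecke eigenfunctions on compact arithmetic surfaces the conjecture is a theorem of Lindenstrauss \cite{Li}. Without Hecke operators, two kinds of restrictions have been found. First, quantum limits have positive entropy \cite{An,AN}. On certain spaces of higher rank this forces a Haar component, by measure rigidity \cite{AS}, but in rank one there is no such rigidity. Second, quantum limits have large support. It is full on surfaces \cite{DJ,DJN}. On complex hyperbolic manifolds (Athreya, Dyatlov and Miller \cite{ADM}) and real hyperbolic manifolds (Kim and Miller \cite{KM}) it contains the sphere bundle of a compact totally geodesic submanifold. These results rest on the fractal uncertainty principles of \cite{BD,Co}. In rank one, neither kind of restriction prevents a quantum limit from being singular with respect to $\mu_L$.

We work in the following setting. Let $X=G/K$ be a rank one symmetric space of noncompact type, with $G$ the identity component of its isometry group. Let $\Gamma\subset G$ be a torsion free cocompact lattice and put $X_\Gamma=\Gamma\backslash X$.

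\begin{thm}\label{main}
There is a constant $c_X>0$, depending only on $X$, such that every quantum limit $\mu$ of $X_\Gamma$ satisfies $\mu\geq c_X\,\mu_L$.
\end{thm}

In particular, for every open $\Omega\subset X_\Gamma$ and every orthonormal sequence of eigenfunctions,
\[
\liminf_{j\to\infty}\int_\Omega|\varphi_j|^2\ \geq\ c_X\,\frac{\mathrm{vol}(\Omega)}{\mathrm{vol}(X_\Gamma)} .
\]
It also follows that $\mu$ has full support, as conjectured in \cite{ADM}. By \cite[Theorem 1.3]{HS}, Theorem \ref{main} holds for the limits of the normalized Patterson--Sullivan distributions as well. We do not prove quantum unique ergodicity, and our constant $c_X$ is small. The next theorem shows that this smallness is due to totally geodesic submanifolds.

Call a proper compact immersed totally geodesic submanifold of $X_\Gamma$ \emph{essential} if it has a tangent plane on which the sectional curvature of $X$ is minimal. In the real hyperbolic case these are all such submanifolds of dimension at least two, and in the complex case they are the complex ones. There are countably many. Since $\mu_L$ is ergodic, we can write
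\begin{equation}\label{decomp}
\mu=\alpha\mu_L+\mu_{tg}+\mu_0 ,
\end{equation}
where $\mu_{tg}$ is the restriction of $\mu$ to the union of their sphere bundles and $\mu_0$ is the rest of the singular part. We write $|\cdot|$ for total mass.

\begin{thm}\label{second}
Every quantum limit satisfies $|\mu_0|\leq\alpha$. In particular, $\mu\geq\frac12\mu_L$ if $X_\Gamma$ has no essential submanifold.
\end{thm}

The last statement applies to all hyperbolic surfaces; see \cite{ADM,KM} for examples in higher dimension. The closest earlier result that we know concerns quantized cat maps. There Faure and Nonnenmacher \cite{FN} bounded the atomic part of a quantum limit by its Lebesgue part, and the weight $\frac12$ does occur \cite{FND}.

The proofs compare the statistics of $\mu$ at two times that differ by the Ehrenfest time. In Section \ref{sec local} we realize them as the position and frequency distributions of one function on $\rr^d$. We use the isometry of \cite[Section 3]{HS} and localized vectors as in \cite{NV}. As in \cite{ADM}, we rely on the fastest directions of the flow and on Ratner's theory.

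The main new tool is Theorem \ref{UP}. It is an uncertainty principle for sets defined by ergodic averages, which need not be porous and may have dimension close to the maximum. Its source is the non-integrability of the geodesic flow, as in Dolgopyat's method \cite{Do}. Nonlinearity also drives the recent uncertainty principle of Cohen and Dyatlov \cite{CD}, applied in \cite{CLT}, which concerns sets for which the volume bound is nearly critical. Theorem \ref{second} follows in Section \ref{sec second}. In Section \ref{sec main} we show that $\mu_{tg}$ cannot carry almost all the mass, by combining the additive energy method of \cite{DZ} with the shearing of unipotent orbits.

\section{Preliminaries}\label{sec prelim}

In this section we fix notation and record some geometric and Fourier analytic facts.

\subsection*{Root Spaces and Horocycles}

Let $G=KAN$ be an Iwasawa decomposition, $M$ the centralizer of $A$ in $K$, $\theta$ the Cartan involution, and $\overline N=\theta N$. Write $\fn=\fv\oplus\fz$, where $\fz$ belongs to the longest root. Thus $\fv=0$ for real hyperbolic space. Put $d=\dim\fn$ and $m=\dim\fz$. Let $H\in\mathfrak a$ act by $\frac12$ on $\fv$ and by $1$ on $\fz$, and put $a_t=\exp tH$. The geodesic flow on $SX_\Gamma=\Gamma\backslash G/M$ is right translation by $a_t$. We call elements $g\in G$ \emph{frames}, and denote the endpoints of $t\mapsto ga_tK$ by $e^\pm(g)\in\partial X=K/M$. Distances on $K/M$ are Riemannian.

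We identify $\overline\fn$ with $\fn$ by $-\theta$, and both with $\rr^d\supset\rr^m=\fz$. The inner product is chosen so that the $\mathfrak a$-component of $[y,x]$ is $(x\cdot y)H$ for $x\in\overline\fn$, $y\in\fn$. Put $u_x=\exp x\in\overline N$ and $s_y=\exp y\in N$. Then
\[
u_xa_t=a_tu_{\delta_tx},\qquad s_ya_t=a_ts_{\delta_{-t}y},\qquad \delta_t(x_\fv,x_\fz)=(e^{t/2}x_\fv,e^tx_\fz).
\]
The spaces $\g_0=\overline\fz+\mathfrak m+\mathfrak a+\fz$ and $\g_1=\overline\fv+\fv$ form a $\mathbb Z/2$-grading of $\g$. The brackets $\overline\fz\times\fv\to\overline\fv$ and $\fz\times\overline\fv\to\fv$ are constant multiples of a Clifford multiplication $(z,v)\mapsto J_zv$, with $J_z$ skew and $J_z^2=-|z|^2$. For $v\ne0$, the space $\mathbb Fv=\rr v+J_\fz v$ is an irreducible submodule of dimension $m+1$. This is the $J^2$-condition of \cite{CDKR}.

For nearby frames define $\beta(w',w)\in\rr$ by $w'^{-1}w\in\overline NMa_{\beta}N$. Suppose that $w,w'$ lie in a fixed compact set and that $e^-(w),e^-(w')$ are at distance $r>0$. Then
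\begin{equation}\label{bruhat}
e^{\beta(w',wu_z)}=c'\big(|z-z_0|^2+c''\big)\quad(z\in\rr^m),\qquad\text{with } c'\geq cr^4,\ c''\geq0 .
\end{equation}
Indeed, write $w'^{-1}w\in\overline NMA\,w_*u_x$, with $w_*$ the nontrivial Weyl element. By \cite[Ch.~IX, Theorem 3.8]{He}, $e^{\beta(e,w_*u_x)}$ is a positive linear combination of $|x_\fv|^4$ and $|x_\fz|^2$. Here this is $O(r^{-4})$, while $\beta(w',w)=O(1)$.

\begin{lem}\label{separation}
Let $w,w'$ be sufficiently close frames in a fixed compact set. If $w'\in\Gamma wu_zM$ with $z\in\rr^m$, $|z|\geq1$, then $e^-(w)$ and $e^-(w')$ are at distance at least $c_\Gamma/|z|$.
\end{lem}

\begin{proof}
Let $w'\in\gamma wu_zM$. Take $r$ much smaller than the injectivity radius and $t=\log(|z|/r)$. If the claim fails, then $w'a_{-t}$ and $wu_za_{-t}$ are both within $O(r)$ of $wa_{-t}$. Hence $\gamma=e$, which contradicts $|z|\geq1$.
\end{proof}

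\subsection*{Totally Geodesic Submanifolds}

Let $\Sigma\subset X$ be complete and totally geodesic, with $\dim\Sigma\ge2$. Let $\fs_\Sigma$ be the Lie algebra generated by its transvections. A frame $g$ is \emph{tangent} to $\Sigma$ if its geodesic lies in $\Sigma$. Then $\fs=\Ad(g^{-1})\fs_\Sigma$ is $\theta$-stable and contains $H$. We also call lifts of essential submanifolds essential; the curvature condition says that $\fs\cap\fz\neq0$. We call $\Sigma$ \emph{full} if $\fs\supset\fz$.

A nonzero nilpotent element of $\fs_\Sigma$ fixes exactly one boundary point, which lies in $\partial\Sigma$. So if $\omega_\fn$ and $\omega_\Sigma$ span the top exterior powers of $\fn$ and $\fs_\Sigma$, then
\begin{equation}\label{wedge}
e^+(g)\in\partial\Sigma\iff\Ad(g)\omega_\fn\wedge\omega_\Sigma=0 .
\end{equation}

\begin{defn}
A continuous $M$-invariant function $f:\Gamma\backslash G\to[0,1]$ is \emph{thin} if there is an $R$ with the following property. For every $g$, the averages of $f(gu_x)$ and of $f(gs_x)$ over any segment in $\rr^m$ of length at least $R$ are at most $\frac1{10}$.
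\end{defn}

\begin{lem}\label{ratner}
Let $\mu_0$ be as in \eqref{decomp}. There are thin functions $f$ with $\int(1-f)\,d\mu_0$ arbitrarily small.
\end{lem}

\begin{proof}
Let $U$ be a one-parameter subgroup of $\exp\fz$ or $\exp\overline\fz$. By Ratner's theorem \cite{Ra}, an ergodic $U$-invariant probability measure is the invariant measure on a closed orbit $\Gamma gL$, with $L\supset U$ connected. The group $L'=gLg^{-1}$ fixes no boundary point. Otherwise its cocompact lattice $\Gamma\cap L'$ would preserve a geodesic, whereas unipotent orbits leave every bounded neighbourhood of a geodesic. So $L'$ is reductive with compact centre, and it has a totally geodesic orbit $\Sigma$ by the Karpelevich--Mostow theorem. If $L\ne G$, then $\Sigma$ is essential and every frame in $gL$ has an endpoint in $\partial\Sigma$.

A frame that is recurrent in both time directions and has an endpoint in $\partial\Sigma$ is tangent to a translate of $\Sigma$. By Poincar\'e recurrence, $\mu_0$-almost no frame has an endpoint in an essential $\partial\Sigma$. Hence almost all the mass of $\mu_0$ lies on a compact $M$-invariant set which is null for all $U$-invariant probability measures, for all $U$. These measures form a compact set. By Dini's theorem, some $f$ equals $1$ on our set and has integral less than $\frac1{10}$ for each of them. Limits of averages over long segments are such measures, so $f$ is thin.
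\end{proof}

\subsection*{Elementary Uncertainty Estimates}

For subsets $E,F$ of a Euclidean space put $\U(E,F)=\|1_E1_F(D)\|_{L^2\to L^2}$, with $D=-i\partial$. This is subadditive in each set. As for any two orthogonal projections,
\begin{equation}\label{two proj}
\|1_E\psi\|^2+\|1_F(D)\psi\|^2\leq1+\U(E,F)\qquad(\|\psi\|=1).
\end{equation}
Let $E^{+r}$ be the $r$-neighbourhood of $E$. A \emph{slab} is a neighbourhood of an affine hyperplane.

\begin{lem}\label{local}
\begin{itemize}
\item[(i)] $\U(E,F)\leq C(r\delta)\sup_w\U(E\cap B(w,r),F^{+\delta})$, where $C(t)<\infty$, and $C(t)\to1$ as $t\to\infty$. The localization may be done in only some of the variables.
\item[(ii)] Let $E$ be a slab of width $r$. If $F$ fills at most a fraction $\kappa$ of each segment of length $1/r$ normal to $E$, then $\U(E,F)^2\leq C\kappa$.
\end{itemize}
The roles of $E$ and $F$ may be exchanged.
\end{lem}

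\begin{proof}
(i) Take $\chi$ of norm one with spectrum in the unit ball. If $f$ has spectrum in $F$, then $\chi(\delta(\cdot-w))f$ has spectrum in $F^{+\delta}$. Apply the local bound to it and integrate over $w$. This gives $C(t)=\|1_{B(0,t)}\chi\|^{-1}$.

(ii) A partial Fourier transform reduces the claim to one variable. If $f$ is supported in $E$, then $|\hat f|^2$ is at most $C$ times its convolution with a rapidly decreasing probability density of scale $1/r$. Integrate this over $F$.
\end{proof}

\section{Local Wave Functions}\label{sec local}

In this section we attach to an eigenfunction a random function on $\rr^d$. Fix a sequence of normalized eigenfunctions $\varphi$ whose Wigner distributions tend to $\mu$. Let $\lambda\to\infty$ be their spectral parameters, evaluated at $H$. Put $h=1/\lambda$ and $T=\log\lambda$.

\subsection*{Gaussian Vectors in the Principal Series}

Let $\pi$ be the spherical principal series with parameter $\lambda$, and let $\mathbf 1$ be its spherical vector. Let $T_\varphi$ be the boundary value of $\varphi$. Then $\Phi f(g)=T_\varphi(\pi(g)f)$ is an equivariant isometry into $L^2(\Gamma\backslash G)$ with $\Phi\mathbf 1=\varphi$ \cite[Lemma 3.3]{HS}. We realize $\pi$ on $L^2(\overline N)=L^2(\rr^d)$, with variable $\xi$. There $\pi(a_t)$ is $e^{i\lambda t}$ times the unitary dilation by $\delta_t$.

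A \emph{window} of widths $(w_1,w_2)$ is the normalized Gaussian $k$ proportional to $\exp(-|\xi_\fv|^2/2w_1^2-|\xi_\fz|^2/2w_2^2)$. Put $\nu_k=|\Phi k|^2dg$. For $z=(x,y)$ put $k_z(\xi)=e^{i\lambda y\cdot\xi}k(\xi-x)$. Consider a box
\[
Q=\{|x_\fv|\leq A_1,\ |x_\fz|\leq A_2,\ |y_\fv|\leq B_1,\ |y_\fz|\leq B_2\},
\]
and put $A_*=A_1^2+A_2$, $B_*=B_1^2+B_2$. We call $Q$ \emph{admissible} if
\begin{equation}\label{admissible}
A_1^2B_*+A_*B_1^2+(A_*B_*)^{3/2}=o(h).
\end{equation}

\begin{lem}\label{weyl}
Let $Q$ be admissible, $w_i\leq A_i$ and $h/w_i\leq B_i$. For $(x,y),z\in Q$, the operators $\pi(u_x)$ and $\pi(s_y)$ act on $k_z$ as translation by $x$ and multiplication by $e^{i\lambda y\cdot\xi}$, up to $o(1)$ in norm.
\end{lem}

\begin{proof}
We have $d\pi(x)=-(x+\frac12[x,\xi])\cdot\partial$. The operator $d\pi(y)$ is $i\lambda+\rho(H)$ times the $H$-coefficient of $\Ad(u_{-\xi})y$, minus the left invariant field given by its $\overline\fn$-component. Give $\fv$ weight $\frac12$ and $\fz$ weight $1$. Every term is then $O(\lambda)$ times a monomial with the same weight in $(x,\xi)$ as in $(y,hD)$. Apart from $x\cdot hD$ and $y\cdot\xi$, such a monomial either has weight at least $\frac32$, or has weight $1$ with two $\fv$-factors on one side. By \eqref{admissible}, these terms are $o(1)$ on $k_z$ for $z\in2Q$, and so is $\rho(H)y\cdot\xi$. Now use Duhamel's formula.
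\end{proof}

Let $v$ be the window of widths $(h^{1/2},h^{1/2})$, and put $\nu=\nu_v$. This measure is $M$-invariant. The next lemma is a version of the usual microlocal lift, cf.\ \cite{Li,NV}.

\begin{lem}\label{lift}
$\nu\to\mu$ weakly.
\end{lem}

\begin{proof}
For smooth $M$-invariant $a$ put $O_a=\Phi^*a\Phi$. Then $[d\pi(Y),O_a]=O_{Ya}$. Thus $f=O_a^*\mathbf 1$ is bounded in $C^1(K/M)$. In the quantization of \cite[Section 4]{HS}, $\langle\Op(a)\varphi,\varphi\rangle$ is the limit of $\langle O_af_j,\mathbf 1\rangle$ as $f_j$ tends to the Dirac mass at $eM$. So it equals $\overline{f(eM)}$. A Gaussian integral gives $|\langle v,\mathbf1\rangle|\asymp h^{d/4}$, and hence
\[
\langle O_av,\mathbf1\rangle=\big(\langle\Op(a)\varphi,\varphi\rangle+o(1)\big)\langle v,\mathbf 1\rangle .
\]
Rescale $\xi$ by $h^{1/2}$. By Lemma \ref{weyl}, every weak limit of $O_a$ commutes with all translations and modulations, so it is a scalar. Therefore
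\[
\langle O_av,\pi(k)v\rangle=\nu(a)\langle v,\pi(k)v\rangle+o(1)
\]
for $k\in K$ within $O(h^{1/2})$ of $M$.

Let $\chi(Y)$ be the $H$-coefficient of $Y\in\g$. By the formulas for $d\pi$ and the Leibniz rule, $(d\pi(Y)-i\lambda\chi(Y))^j$ is $O(\lambda^{j/2})$ on both $v$ and $O_av$. The same holds for $\pi(k)v$, with $\chi\circ\Ad(k^{-1})$ in place of $\chi$. By the spectral theorem, both inner products above are $O((1+h^{-1/2}\mathrm{dist}(k,M))^{-j})$ for every $j$. Integrate over $K$ and use $\int\pi(k)v\,dk=\langle v,\mathbf 1\rangle\mathbf 1$. This gives $\langle O_av,\mathbf1\rangle=(\nu(a)+o(1))\langle v,\mathbf1\rangle$.
\end{proof}

\subsection*{The Two Ends of the Ehrenfest Interval}

A window \emph{fits} $Q$ if $w_i=o(A_i)$ and $h/w_i=o(B_i)$.

\begin{lem}\label{transfer}
For admissible $Q$ there are a random $g\in\Gamma\backslash G$ and a random unit vector $\psi\in L^2(\rr^d)$ with the following property. Let $k$ fit $Q$, and draw $z=(x,y)$ with density $(2\pi h)^{-d}|\langle k_z,\psi\rangle|^2$. Then $z\in Q$ with probability $1-o(1)$, and the laws of $gu_xs_y$ and $gs_yu_x$ are within $o(1)$ of $\nu_k$ in total variation.
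\end{lem}

\begin{proof}
Write $Q=Q'\times Q''$ and $\Pi=1_{Q'}(\xi)1_{Q''}(hD)$. The operator $\Phi\Pi$ is Hilbert--Schmidt. So $\Phi\Pi f(g)=\langle f,\psi_g\rangle$, with $\int\|\psi_g\|^2dg=(2\pi h)^{-d}|Q|$. Draw $g$ with density proportional to $\|\psi_g\|^2$, and put $\psi=\psi_g/\|\psi_g\|$. Then $(g,z)$ has density $|Q|^{-1}|\Phi\Pi k_z(g)|^2$. For all but a fraction $o(1)$ of the $z\in Q$ we have $\Pi k_z=k_z+o(1)$. By Lemma \ref{weyl}, the density is within $o(1)$ in $L^1$ of $|Q|^{-1}1_Q(z)|\Phi k(gu_xs_y)|^2$. The same is true for the other order.
\end{proof}

Call a random point \emph{$\nu$-distributed up to $(\epsilon_0,\epsilon_1)$} if, with probability $1-o(1)$, it equals $g_*\exp Y_0\exp Y_1$. Here $g_*$ is coupled to it and has law $\nu$, and $Y_i\in\g_i$, $|Y_i|\leq C\epsilon_i$. Put $\iota x=(h^{1/4}x_\fv,x_\fz)$.

\begin{prop}\label{ends}
Fix $0<\eps\leq\frac1{100}$ and put $\eta=\eps/100$. There are random $g,\psi,x,y$ such that, given $(g,\psi)$, the points $x,y\in\rr^d$ have densities $|\psi|^2$ and $|\hat\psi|^2$, and such that the following holds.
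\begin{itemize}
\item[(a)] With probability $1-o(1)$, $|x_\fz|,|y_\fz|\leq h^{-\eta}$ and $|(\iota x)_\fv|,|(\iota y)_\fv|\leq h^\eps$.
\item[(b)] The points
\[
g_+=ga_{T/2}u_{\iota x},\qquad g_-=ga_{-T/2}s_{\iota y}
\]
are $\nu$-distributed up to $(h^{\eta/4},h^{1/2-4\eps})$. The point $g$ is $\nu$-distributed up to $(h^{\eta/4},h^{1/4+\eps})$.
\item[(c)] Let $\delta>0$ and $|t|\leq T/10$. If $g_*$ has law $\nu$, then $g_*a_t$ is $\nu$-distributed up to $h^{1/2-\delta}e^{|t|}$ in both components.
\end{itemize}
\end{prop}

\begin{proof}
If $k$ and $k'$ fit the same admissible box, Lemma \ref{transfer} couples $\nu_k$ and $\nu_{k'}$ up to elements from that box. For (c), take $v$ and $\pi(a_{-t})v$, and all radii equal to $h^{1/2-\delta}e^{|t|}$ with $\delta$ small.

For (a) and (b) take $A_1=B_1=h^{1/4+\eps}$ and $A_2=B_2=h^{1/2-\eta}$. The window $v$ gives the claim about $g$. Draw $x$ using the widths $(h^{3/4-2\eps},h^{1/2+\eta/2})$, and $y$ using the widths $(h^{1/4+2\eps},h^{1/2-\eta/2})$. These variables are the position and the momentum of $\psi$, plus independent Gaussians. We absorb the Gaussians by translating $\psi$ in phase space, and then rescale by $h^{-1/2}$.

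Up to a stable factor within the stated error, $g_+$ has law $\nu_k+o(1)$, where $k$ has widths $(h^{1/2-2\eps},h^{\eta/2})$. Join these widths to $(h^{1/2},h^{1/2})$ by interpolating the exponents linearly. Along the way, the boxes $A_i=h^{-\eta/20}w_i$, $B_i=h^{1-\eta/20}/w_i$ are admissible. So boundedly many couplings lead from $\nu_k$ to $\nu$. Their product is within the stated error, because $\g=\g_0\oplus\g_1$ is a grading. The argument for $g_-$ is symmetric.
\end{proof}

\section{An Uncertainty Principle for Typical Sets}\label{sec UP}

No eigenfunctions occur in this section, and $x,y,\xi$ lie in $\rr^m$. Fix thin functions $f_1,f_2,\dots$. Constants may depend on them and on $\Gamma$. Sets, base points and time intervals depend on a parameter $n\to\infty$. Time intervals have integer endpoints and length comparable to $n$.

\begin{defn}
A position set $E$ is \emph{typical on} $[t_1,t_2]$ if there is a base point $g$ such that, for all $i$ and all $\delta>0$,
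\[
\liminf_{n\to\infty}\ \inf_{x\in E}\ \inf_{B}\ \frac1{|B|}\sum_{t\in B\cap\mathbb Z}f_i(gu_xa_t)\geq1-2^{-i}.
\]
Here $B$ runs over the subintervals of $[t_1,t_2]$ of length at least $\delta n$. Typical frequency sets $F$ are defined in the same way with $g's_ya_t$, for some base point $g'$.
\end{defn}

Translations preserve typicality, and dilations shift the interval. The sets $E^{+e^{-t_2+o(n)}}$ and $F^{+e^{t_1+o(n)}}$ are again typical. Base points are arbitrary, so all estimates below are uniform in them.

\begin{thm}\label{UP}
If $E$ and $F$ are typical on the same interval, then $\U(E,F)\to0$.
\end{thm}

The idea is to encode a function concentrated on $E$ and $F$, on blocks of scales of doubling length. The two halves of a block are glued by a phase that is very sensitive to a small dilation, and the geodesic flow makes this dilation random. Each doubling then saves a fixed amount of code length per scale, which cannot go on indefinitely.

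\subsection*{Non-concentration}

We use the following consequence of Azuma's inequality, applied along residue classes. Let $(\mathcal F_j)$ be a filtration. Let $Z_1,\dots,Z_\ell\in[0,1]$, where $Z_j$ is within $\frac1{100}$ of an $\mathcal F_{j+C}$-measurable variable. Suppose that $\EE(Z_j|\mathcal F_j)\leq\frac15$ on an event $\Omega_j\in\mathcal F_j$. Then
\begin{equation}\label{azuma}
\PP\Big(\sum1_{\Omega_j}\geq c\ell,\ \ \sum(1-Z_j)\leq\tfrac23c\ell\Big)\leq C'e^{-c'\ell},
\end{equation}
where $c',C'>0$ depend only on $c$ and $C$.

\begin{lem}\label{slabs}
There is $c_0>0$ with the following property. Let $F$ be typical on $[t_1,t_2]$. Suppose that in each ball of radius $e^{-t_1}$ the set $E$ is covered by $q$ slabs of width $e^{-t_2}$. Then $\U(E,F)^2\leq Cq\,e^{-c_0(t_2-t_1)}$ for large $n$. The analogous statement holds for typical $E$.
\end{lem}

\begin{proof}
Let $y$ be uniform on a segment of length $e^{t_2}$. Let $\mathcal F_j$ be its dyadic subdivision into pieces of length between $Re^{t_2-j}$ and $2Re^{t_2-j}$, where $R$ comes from the thinness of $f_1$. Apply \eqref{azuma} to $Z_j=f_1(g's_ya_{t_2-j})$. It shows that $F^{+e^{t_1}}$ fills an exponentially small fraction of the segment. Now use Lemma \ref{local}.
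\end{proof}

From now on $\eps>0$ is small, $\ell\asymp n$, $\ell\le n$ and $L=e^\ell$. The next proof is an elementary instance of the flattening of convolution powers, cf.\ \cite{Ho,Kh}.

\begin{lem}\label{osc}
There is $c_1=c_1(\eps)>0$ with the following property. Let $E$ be typical on $[0,\ell]$ and $F$ on $[-\ell,0]$. Let $\psi_1,\psi_2$ be unit vectors, $\psi_1$ with support in $E$ and $\psi_2$ with spectrum in $F$. Let $\xi$ and $x$ have densities $|\hat\psi_1|^2$ and $|\psi_2|^2$. Then, for large $n$ and every matrix $\kappa$ with $L^{-2+\eps}\leq\|\kappa\|\leq L^{-1}$,
\[
\EE_\xi\big|\EE_xe^{i\xi\cdot\kappa x}\big|\leq L^{-c_1}.
\]
\end{lem}

\begin{proof}
Let $V=\kappa(x-x')$, with $x'$ an independent copy of $x$. Let $S$ be a sum of $k$ independent copies of $V$. The $2k$-th power of the left side is at most $\EE_S\EE_\xi e^{i\xi\cdot S}$. Moreover,
\[
|\EE_\xi e^{i\xi\cdot S}|^2\leq\int|\psi_1(x_0)|^21_E(x_0+S)\,dx_0 .
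\]
So it suffices to find a fixed $k$ with $\PP(x_0+S\in E)\leq L^{-c}$ for all $x_0$.

Let $V_j$ be the dyadic cube of side in $[e^{-j},2e^{-j})$ that contains $V$. Consider a set with one cube of generation $\ell$ in each unit cube. In each ball of radius $L$, its preimage under $\kappa$ is covered by $O(1)$ slabs of width $L^{1-\eps}$. By Lemma \ref{slabs}, $V$ lies in this set with probability $O(L^{-\eps c_0})$. Hence $\PP(V_\ell|V_0)\leq L^{-\eps c_0/2}$ outside an event of exponentially small probability. The same holds if the indices $0,\ell$ are changed by $O(1)$.

Call $j$ \emph{active} if the variance of $V$ given $V_j$ is at least $\epsilon e^{-2j}$. Fix a large $q$, and then a small $\epsilon$. The sum of $\PP(V_{j+q}|V_j)^{1/2}$ over the subcubes of $V_j$ is always at most $(2e^q)^{m/2}$, and it is at most $2^m+1$ if $j$ is inactive. Along a residue class modulo $q$, divide the product of the numbers $\PP(V_{j+q}|V_j)^{-1/2}$ by the product of these bounds. The quotient has expectation at most one. By Markov's inequality, at least $c\ell$ indices are active, outside an exponentially small event. Therefore at least $c\ell/2$ indices are active for at least $ck/2$ of the $k$ copies. Here $c$ and $\epsilon$ do not depend on $k$.

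Fix $i$ with $2^{-i}<c/4$. Let $\mathcal F_j$ be generated by the cubes $V_j$ of all copies, and let $\Omega_j$ be the event that $j$ is active for at least $ck/2$ of them. Condition on $\mathcal F_j$. On $\Omega_j$, the centred variable $e^jk^{-1/2}(S-\EE(S|\mathcal F_j))$ is a sum of independent terms of size $O(k^{-1/2})$, with total variance in $[c\epsilon/2,C]$. For large $k$ it is therefore close to a Gaussian. Along its longest axis, a Gaussian of large variance is a mixture of uniform measures on segments, most of them long. Put
\[
Z_j=f_i(gu_{x_0+S}a_t),\qquad t=j-\lfloor\log(\sqrt k/R)\rfloor .
\]
Choose first $R$ and then $k$ large. Since $f_i$ is thin and uniformly continuous, $\EE(Z_j|\mathcal F_j)\leq\frac15$ on $\Omega_j$. If $x_0+S\in E$, then $\sum(1-Z_j)\leq c\ell/3$. So \eqref{azuma} applies.
\end{proof}

\subsection*{An Entropy Inequality}

We write $\sH$ and $\sI$ for Shannon entropy and mutual information, and $\mathsf S(\omega)=-\tr\omega\log\omega$ for the entropy of a state. The symbol $[b]_r$ denotes the cell containing $b$ in a fixed nested system of partitions into cells of size about $e^{-r}$.

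A \emph{code} is a positive operator $R$ on $L^2(\rr^m)$ with $\tr R\leq1$. With $\vartheta=e^{-10mn}$, its \emph{cost} in a state $\omega$ is
\[
\sC(\omega,R)=-\tr\omega\log(R+\vartheta)\in[-1,10mn].
\]
Changing $\omega$ by $o(1)$ in trace norm changes the cost by $o(n)$. The logarithm is operator monotone, so the average of $q$ codes costs at most $\log q$ more than any of them. If a projection $P$ has expectation $1-o(1)$, then $PRP$ costs at most $o(n)$ more than $R$, because $R\leq2(PRP+P^\perp RP^\perp)$.

Let $\phi_z$, $z=(x,\xi)$, be the standard Gaussian translated by $x$ and then modulated by $\xi$. Normalize $dz$ so that $\int|\phi_z\rangle\langle\phi_z|\,dz=1$. Put $D_bf=|\det b|^{1/2}f(b\,\cdot)$.

Let $E,F$ be as in Lemma \ref{osc}. Let $R_1=1_ER_11_E$ be a code that is block diagonal for a partition of position space into cubes of side $\asymp1$. Let $R_2$ be a code with the same properties in frequency, with $F$ in place of $E$. Put
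\[
\Delta(z)=\langle R_1\phi_z,\phi_z\rangle+\langle R_2\phi_z,\phi_z\rangle+L^{-3m}.
\]

\begin{prop}\label{twist}
Fix $0<\gamma<\min(c_1,\eps)/10$. Let $b$ be a random matrix with $\|b-1\|\leq CL^{-1-\eps}$. Let $\omega=\omega_b$ be states supported in the spectral subspace $x^2+D^2\leq(nL/2)^2$. Then
\begin{multline*}
\EE\Big[\mathsf S(\omega)-\int_{|z|\leq nL}\langle\omega\phi_z,\phi_z\rangle\log\Delta(z)\,dz\Big]\\
\leq\EE\big[\sC(\omega,R_1)+\sC(D_b\omega D_b^*,R_2)\big]-\frac{\gamma}{m^2}\Big(\sH([b]_{(2-\eps)\ell})-6\gamma\ell\Big)+o(n).
\end{multline*}
\end{prop}

\begin{proof}
We first interpolate, following the method of \cite{SBT}. Put $\kappa=b-1$ and
\[
\cT_\zeta=\int_{|z|\leq nL}\Delta(z)^{-\zeta}e^{i\xi\cdot\kappa x}|\phi_z\rangle\langle\phi_z|\,dz,
\]
\[
f(\zeta)=\tr\big[\omega^{1-\zeta}D_b^*(R_2+\vartheta)^\zeta\,\cT_\zeta\,(R_1+\vartheta)^\zeta\big].
\]
For $|z|\leq nL$, the vector $D_b\phi_z-e^{i\xi\cdot\kappa x}\phi_z$ is the phase space translate by $z$ of a Schwartz function of size $O(nL^{-\eps})$. By Schur's test, in such an integral with a symbol of size $O(n)$ we may replace the phase by a factor $D_b$ on the left, with error $O(L^{-\eps/2})$. Hence $f(0)=1+O(L^{-\eps/2})$ and
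\[
f'(0)=\mathsf S(\omega)-\int_{|z|\le nL}\langle\omega\phi_z,\phi_z\rangle\log\Delta\,dz-\sC(\omega,R_1)-\sC(D_b\omega D_b^*,R_2)+o(1).
\]
Also $f''=O(n^2)$ on $[0,n^{-2}]$, and $|f(it)|\leq1$. By H\"older's inequality and the choice of $\vartheta$,
\[
|f(\tfrac14+it)|\leq\Psi_t(b)^{1/4}+L^{-1},\qquad\Psi_t(b)=\big\|R_2^{1/4}\cT_{1/4+it}R_1^{1/4}\big\|_4^4 ,
\]
where $\|\cdot\|_4$ is the Schatten norm. Apply the subharmonicity of $\log|f|$ at $\zeta=n^{-2}$ in the strip $0\leq\mathrm{Re}\,\zeta\leq\frac14$. We obtain a probability measure $p$, independent of $b$, with
\begin{equation}\label{hirschman}
\mathrm{Re}\,f'(0)\leq\int\log(\Psi_t(b)+L^{-4})\,p(dt)+O(1).
\end{equation}

Fix $t$ and expand $\Psi_t=\tr(\cT^*R_2^{1/2}\cT R_1^{1/2})^2$ as an integral over $z_1,\dots,z_4$. Put $r_j(z,z')=|\langle R_j^{1/2}\phi_z,\phi_{z'}\rangle|$. The integrand has modulus
\[
w=r_1(z_1,z_2)\,r_2(z_2,z_3)\,r_1(z_3,z_4)\,r_2(z_4,z_1)\prod_j\Delta(z_j)^{-1/4}.
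\]
By block diagonality we may restrict to the region where $|x_1-x_2|$, $|\xi_2-\xi_3|$, $|x_3-x_4|$ and $|\xi_4-\xi_1|$ are at most $n$, with error $O(e^{-cn^2})$. There the only factor depending on $b$ is
\[
e_b=\exp\big(i(\xi_1-\xi_2)\cdot\kappa(x_2-x_3)\big),
\]
up to $O(n^2L^{-\eps})$. We have $w=(w_1w_2w_3w_4)^{1/4}$, where
\[
w_2=r_1(z_1,z_2)^2\,r_2(z_2,z_3)^2/\Delta(z_2),
\]
and the other $w_j$ are the analogous terms at the other corners. In our region $z_4$ lies within $2n$ of $(x_3,\xi_1)$. Since $\int r_j(z,z')^2dz'=\langle R_j\phi_z,\phi_z\rangle\leq\Delta(z)$, we get $\int w_j\leq n^C$. In particular $\Psi_t\leq n^C$.

Suppose that $b_1,\dots,b_q$ are $L^{-2+\eps}$-separated and that $\Psi_t(b_j)\geq L^{-\gamma}$ for all $j$. By H\"older's inequality,
\[
q^4L^{-4\gamma}\leq n^Cq^2\int w_2\,\Big|\sum_je_{b_j}\Big|^2dz_1dz_2dz_3 ,
\]
where $z_1$ and $z_3$ are now unrestricted. Given $z_2$, the variables $\xi_1$ and $x_3$ are independent under $w_2$. Up to independent Gaussian shifts, they are the frequency of $R_1^{1/2}\phi_{z_2}$ and the position of $R_2^{1/2}\phi_{z_2}$. The first function has support in $E$ and the second has spectrum in $F$. So Lemma \ref{osc} bounds the cross terms, and $L^{-4\gamma}\leq n^C(q^{-1}+L^{-c_1})$. Thus $q\leq L^{5\gamma}$.

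The variable $[b]_{(2-\eps)\ell}$ takes at most $L^{m^2}$ values. Hence
\[
\sH([b]_{(2-\eps)\ell})\leq6\gamma\ell+m^2\ell\,\PP\big(\Psi_t(b)<L^{-\gamma}\big).
\]
Taking expectations in \eqref{hirschman} completes the proof.
\end{proof}

\subsection*{Proof of Theorem \ref{UP}}

Let $\U_*$ be the supremum of $\limsup\U(E,F)$ over all typical pairs. We first show that $\U_*\leq\U_*^2$. Let $t$ be the midpoint of the interval. Convolve the indicator function of $E^{+ne^{-t}}$ with a probability density of scale $e^{-t}$ and spectrum in $B(0,e^t)$. The result $\chi$ is $1-o(1)$ on $E$ and $o(1)$ outside $E^{+2ne^{-t}}$. Let $f$ have spectrum in $F$. The left half of the interval gives $\|\chi f\|\leq(\U_*+o(1))\|f\|$. Since $\chi f$ has spectrum in $F^{+e^t}$, the right half gives $\|1_E\chi f\|\leq(\U_*+o(1))\|\chi f\|$.

So we may assume, for a contradiction, that $\U_*=1$. A diagonal argument gives sets $E,F$ typical on $[0,n]$, and unit vectors $\psi$ with spectrum in $F$ and $\|1_E\psi\|\to1$. We may take $n$ to be a power of two. By Lemma \ref{local}(i), we may assume that $E$ and $F$ have diameters at most $n$ and $ne^n$. We pass to subsequences freely. A time $t$ is \emph{dyadic} if $t/n$ is a fixed dyadic rational.

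\medskip\noindent\emph{Cubes.}
Take shifted dyadic grids in position and in frequency. A cube $I_t$ has side $\asymp e^{-t}$, and a frequency cube $J_t$ has side $\asymp e^t$. Let $P_I$ and $Q_J$ be the corresponding projections. We choose the shifts so that, for each dyadic $t$, the densities $|\psi|^2$ and $|\hat\psi|^2$ give mass $o(1)$ to the points within relative distance $1/n$ of the faces. A random shift does this. For dyadic $t_1<t_2$,
\begin{equation}\label{commute}
\sum_{I_{t_1},J_{t_2}}\|[P_I,Q_J]\psi\|^2=o(1).
\end{equation}
Indeed, the sum is $\EE\|[P,Q]\psi\|^2$, where $P=\sum\pm P_I$ and $Q=\sum\pm Q_J$ have random signs. Smooth both multipliers at relative scale $n^{-2}$ with band limited kernels. This changes the expression by $o(1)$, and the smoothed multipliers commute up to $o(1)$.

Put $\psi_{IJ}=Q_JP_I\psi$, and give $(I_{t_1},J_{t_2})$ the law $\|\psi_{IJ}\|^2$. By \eqref{commute}, these laws are consistent up to $o(1)$ as $t_1,t_2$ vary. Outside an event of probability $o(1)$, which we treat as a single atom, they take $e^{O(n)}$ values. So their entropies are consistent up to $o(n)$. The smoothing also shows that, up to total mass $o(1)$, the $\psi_{IJ}$ have position in $I\cap E^{+n^2e^{-t_2}}$ and frequency in $J\cap F^{+n^2e^{t_1}}$.

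\begin{lem}\label{indep}
For every $\delta>0$ there is a dyadic interval $B_0=[t',t'']$ such that, with $Z=(I_{t'},J_{t''})$,
\[
\sI(I_{t_1}:J_{t_2}\,|\,Z)\leq\delta|B_0|+o(n)\qquad\text{for all dyadic }t_1<t_2\text{ in }B_0 .
\]
\end{lem}

\begin{proof}
To a rectangle $[t',t_1]\times[t_2,t'']$ with $t_1<t_2$ assign $\lim n^{-1}\sI(I_{t_1}:J_{t_2}|I_{t'},J_{t''})$. By the chain rule this is nonnegative and additive, and a disjoint family has total mass at most $m$. Suppose the lemma fails. Then the dyadic intervals of generation $k$ give a family of mass at least $\delta$ that lies within $2^{-k}n$ of the diagonal without touching it. Infinitely many of these families are disjoint, which is impossible.
\end{proof}

From now on all entropies are conditional on $Z$, and all codes may depend on $Z$.

\medskip\noindent\emph{Data and costs.}
We work modulo the subgroup of $M$ that centralizes $\fz$. An element $b\in MA$ is then a conformal matrix, through $bu_xb^{-1}=u_{bx}$. Choose a finite union $\Xi$ of small compact pieces of sets $g_j\exp(\overline\fv)N$ such that every point of $\Gamma\backslash G$ has the form $\sigma bu_z$, with $\sigma\in\Xi$ and $b,z$ bounded. The map $(\sigma,b,z)\mapsto\sigma bu_z$ is a local diffeomorphism of bounded multiplicity. For each cube $I=I_t$ choose $x_I$ within $O(e^{-t})$ of $I$ with
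\[
gu_{x_I}a_t=\sigma_tb_t .
\]
For $J=J_t$ let $\xi_J$ be its lowest corner, and put $g'_t=g's_{\xi_J}a_t$.

For a dyadic interval $B=[t_1,t_2]\subset B_0$, let $\omega_B$ be the random pure state defined by $e^{-i\xi_J\cdot x}\psi_{IJ}(x+x_I)$. The \emph{data} of $B$ are $\sigma_{t_1}$, $b_{t_1}$ and $g'_{t_2}$, to precision $e^{-(1+\eps)|B|}$. Let $\sK(B)$ be the infimum of $\EE\,\sC(\omega_B,R)$ over codes $R$ depending on the data. A normalized spectral projection of a harmonic oscillator shows that
\begin{equation}\label{trivial}
-1\leq\sK(B)\leq m|B|+o(n).
\end{equation}
For $|B|=2\ell$ put
\[
\Theta(B)=\sH\big([b_{t_1}]_{(2-\eps)\ell}\ \big|\ [\sigma_{t_1}]_{3\ell},\,[b_{t_1}]_{(1+\eps)\ell}\big).
\]

\begin{lem}\label{recursion}
Let $B',B''$ be the left and right halves of $B$. Then
\[
\sK(B)\leq\sK(B')+\sK(B'')-\gamma m^{-2}\big(\Theta(B)-3\gamma|B|\big)+C\delta|B_0|+o(n).
\]
\end{lem}

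\begin{proof}
Dilate so that $B=[-\ell,\ell]$, and write $\sigma,b$ for $\sigma_{-\ell},b_{-\ell}$. Let $\mathcal D$ consist of $[\sigma]_{(2+2\eps)\ell}$, $[g'_\ell]_{(2+2\eps)\ell}$, the coarser cell $[b]_{(1+\eps)\ell}$, and the position of $x_I$ modulo the grid of time $0$, to precision $n^{-2}$. The last item has entropy $O(\log n)$. Let $\hat\sigma,\hat b$ represent the cells, and put $\tilde b=\hat b^{-1}b$. Let $\omega$ be the expectation of $D_{\tilde b}^*\omega_BD_{\tilde b}$ given $\mathcal D$ and $[b]_{(2+2\eps)\ell}$. With errors $o(1)$, we may round $\tilde b$ to this finer precision and truncate $\omega$ as in Proposition \ref{twist}. The codes $D_{\tilde b}\omega D_{\tilde b}^*$ give
\begin{equation}\label{rec1}
\sK(B)\leq\EE\,\mathsf S(\omega)+o(n).
\end{equation}

Given $\mathcal D$, let $E_{\mathcal D}$ be the union of the sets $\tilde b(I\cap E^{+n^2/L}-x_I)$. Let $F_{\mathcal D}$ be the union of the sets $J\cap F^{+n^2/L}-\xi_J$. Errors of size $L^{-2-2\eps}$ stay $o(1)$ for time $2\ell$, and $\tilde b$ commutes with the flow. So these sets are typical on $B$.

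Let $I',J'$ be the cubes of time $0$, recorded relative to $x_I$ and $\xi_J$. The pair $(\mathcal D,J')$ determines the data of $B'$ up to $O(1)$ choices. Average nearly optimal codes for these choices, modulate the result to $J'$, and compress it to $J'\cap F_{\mathcal D}$. Let $R_2$ be the direct sum over $J'$, with weights $\PP(J'|\mathcal D)$. Then
\begin{equation}\label{rec2}
\EE\,\sC(D_{\tilde b}\omega D_{\tilde b}^*,R_2)\leq\sH(J'|\mathcal D)+\sK(B')+o(n).
\end{equation}

For $B''$, let $x$ be the chosen point of $I'$, relative to $x_I$. Then
\[
\sigma_0b_0=\sigma\hat b\,a_\ell\,u_{\tilde bx}\,\tilde b
\]
lies within $O(L^{-1-\eps})$ of $\hat\sigma\hat ba_\ell u_{\tilde bx}$, and $(\mathcal D,I')$ determines $\tilde bx$ up to $O(1)$. By the choice of $\Xi$, this pair determines $\sigma_0$, $b_0$ and $\tilde bx$ to precision $L^{-1-\eps}$, up to $O(1)$ choices. Dilations and translations of size $L^{-1-\eps}$ change $\omega_{B''}$ by $o(1)$. The cubes $\tilde bI'$ are within $O(n^{-2})$ of a grid determined by $\mathcal D$. So the same construction, together with \eqref{commute}, gives a block diagonal code $R_1$ supported on $E_{\mathcal D}$ with
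\begin{equation}\label{rec3}
\EE\,\sC(\omega,R_1)\leq\sH(I'|\mathcal D)+\sK(B'')+o(n).
\end{equation}

Next let $t>0$ be a small dyadic time with $t\leq\delta|B_0|$, and draw $z$ with density $\langle\omega\phi_z,\phi_z\rangle$. Away from the faces of a product $I_{-t}\times J_t$, both of its projections fix $\phi_z$ up to a negligible error. So the product containing $z$ has the law defined above, up to $o(1)$. The mean value inequality for Bargmann transforms gives $\Delta(z)\leq C\int_{B(z,1)}\Delta$. Also $\int_{|z|\leq nL}\Delta\leq3$. By Gibbs' inequality, $-\EE\log\Delta(z)$ is at least the entropy of this product given $\mathcal D$, minus $o(n)$. Each item of $\mathcal D$ is a function of $I_{-\ell}$ or of $J_\ell$. Hence Lemma \ref{indep} gives
\begin{equation}\label{rec4}
-\EE\log\Delta(z)\geq\sH(I'|\mathcal D)+\sH(J'|\mathcal D)-C\delta|B_0|-o(n).
\end{equation}
It also gives $\sH([b]_{(2-\eps)\ell}|\mathcal D)\geq\Theta(B)-\delta|B_0|-o(n)$. Apply Proposition \ref{twist} to $\tilde b$ for each value of $(\mathcal D,Z)$, and insert \eqref{rec1}--\eqref{rec4}.
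\end{proof}

\noindent\emph{Randomness of the dilation.}
Let $(x,J_{t''})$ have the law $|Q_J\psi(x)|^2dx$. This is consistent with the laws above. Put $g(t)=gu_xa_t$. Fix a finite partition of $\Gamma\backslash G/M$ into sets of small diameter. The \emph{word} of an interval lists the sets visited by $g(t)$ at its integer times. Let $\sI(B)$ be the mutual information between the words of the two halves of $B$. As in \cite{BPS}, past and future are nearly independent at most scales: the sum of $\sI(B)$ over any fixed number of generations telescopes, and is at most $C|B_0|$.

\begin{lem}\label{holonomy}
Let $|B|=32\ell$, and let $t_\pm$ be the midpoints of the halves of $B$. Then
\[
\sI(B)+\sum_\pm\sH\big([b_{t_\pm}]_\ell\,\big|\,[\sigma_{t_\pm}]_{3\ell}\big)\geq c_2\ell-o(n),\qquad c_2=c_0/100 .
\]
\end{lem}

\begin{proof}
Normalize the midpoint of $B$ to $0$. Let $Y_\pm$ consist of the word of the corresponding half and the cell $[g(t_\pm)M]_\ell$. The word determines $g(t_\pm)$ modulo $MA$ to precision $O(e^{-4\ell})$. So it determines $[\sigma_{t_\pm}]_{3\ell}$, and together with $[b_{t_\pm}]_\ell$ it determines $Y_\pm$, each up to $O(1)$ choices. It therefore suffices to show that $\sI(Y_-:Y_+)\geq c_2\ell-O(1)$.

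For each value of $Y_\pm$ choose a trajectory with that value, and let $w_\pm$ be its frame at time $0$, lifted to a fixed lift of its partition set. Then $w_-\in g(0)\overline NM$ and $w_+\in g(0)MN$, up to $O(e^{-\ell})$. Thus $w_-$ and $w_+$ always lie over the same set of the partition, and $\beta(w_-,w_+)=O(e^{-\ell})$. We show that this event has probability $O(e^{-c_2\ell})$ when $Y_-$ and $Y_+$ are drawn independently given $Z$. This implies the bound on the mutual information.

So fix $w_-$. We must bound the probability that a lift $w$ of $g(0)M$ is close to $w_-$ and satisfies $\beta(w_-,w)=O(e^{-\ell})$. Each $Q_J\psi$ has spectrum in $F$, so Lemma \ref{slabs} applies.

Consider first the $x$ for which $e^-(w)$ is within $e^{-\ell/100}$ of $e^-(w_-)$. By Lemma \ref{separation}, they occupy $O(1)$ unit balls in each ball of radius $e^{\ell/100}$. This gives the required bound.

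By \eqref{bruhat}, the remaining $x$ in a unit ball lie within $e^{-2\ell/5}$ of $O(1)$ spheres or points. A sphere of radius at most $e^{-\ell/10}$ lies in a slab of width $O(e^{-\ell/10})$. The neighbourhood of a larger sphere meets each ball of radius $e^{-\ell/5}$ within a slab of width $O(e^{-3\ell/10})$. In both cases the probability is $O(e^{-c_0\ell/10})$.
\end{proof}

By the chain rule,
\[
\sH\big([b_t]_\ell\,\big|\,[\sigma_t]_{3\ell}\big)\leq\sum_{\eps\leq2^{-j}\leq1}\Theta([t,t+2^{-j}\ell])+C\eps\ell+o(n).
\]
Fix $\eps$ with $C\eps<c_2/4$. The times $t_\pm$ are odd multiples of $8\ell$, so each of them arises from only one $B$. Summing Lemma \ref{holonomy} over the first $k$ generations inside $B_0$ gives
\[
\sum\Theta(B)\geq(c_2k/64-C_\eps)|B_0|-o(n).
\]
Now sum Lemma \ref{recursion} over these generations and use \eqref{trivial}:
\[
0\leq m-\gamma m^{-2}\big(c_2k/64-C_\eps-3\gamma k\big)+C2^k\delta .
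\]
This is false if we choose $\gamma$ small, then $k$ large, and then $\delta$ small. Theorem \ref{UP} is proved.

\section{Proof of Theorem \ref{second}}\label{sec second}

In this section we describe how orbits pass essential submanifolds, and combine this with Theorem \ref{UP}.

\subsection*{Approaching and Leaving a Submanifold}

Let $\FF$ be a finite union of $\Gamma$-orbits of essential $\Sigma\subset X$. It is locally finite. Put
\[
d^+(g,\Sigma)=\min\{|x|:e^+(gu_x)\in\partial\Sigma\},\qquad d^-(g,\Sigma)=\min\{|y|:e^-(gs_y)\in\partial\Sigma\}.
\]
We say that $g$ is \emph{near} $\Sigma$ if $d^\pm\leq r_0$, where $r_0$ is small and depends only on $X$. In that region the $d^\pm$ are Lipschitz, and $g$ is within $O(d^++d^-)$ of a tangent frame. A frame is near $O_\FF(1)$ members of $\FF$. For $t>0$, the flow multiplies $d^+$, and divides $d^-$, by a factor in $[e^{t/2},e^t]$. So $ga_t$ is near $\Sigma$ for $t$ in an interval, which we write as $[-p,q]$.

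For full $\Sigma$ we use better coordinates. The tangent frames are invariant under right translation by $\exp\g_0$. A nearby frame is uniquely $g_0\exp(\zeta^++\zeta^-)$, with $g_0$ tangent and with $\zeta^+\in\overline\fv$, $\zeta^-\in\fv$ orthogonal to $\fs$. Right translation by $\exp\g_0$ acts on $\zeta^++\zeta^-$ by the adjoint representation. We replace $d^\pm$ by the comparable quantities $|\zeta^\pm|$. Then $d^+=r_0e^{-q/2}$ and $d^-=r_0e^{-p/2}$.

For large $\tau$ define subsets of $\Gamma\backslash G$ as follows.
\begin{itemize}
\item[$\cA^+$:] some full $\Sigma\in\FF$ has $d^-\leq e^{-\tau}$ and $d^+\leq e^{-\tau}d^-$ (the orbit approaches $\Sigma$).
\item[$\cA^-$:] some full $\Sigma\in\FF$ has $d^+\leq e^{-\tau}$ and $d^-\leq e^{-\tau}d^+$ (the orbit leaves $\Sigma$).
\item[$\cB$:] some $\Sigma\in\FF$ which is not full has $d^\pm\leq e^{-\tau}$.
\end{itemize}

\begin{lem}\label{deep}
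Let $\mathcal M(\eps)$ be the limit superior, as $\lambda\to\infty$, of the $\nu$-expected number of $\Sigma\in\FF$ with $d^\pm\leq h^{1/2-\eps}$. Then $\mathcal M(\eps)\to0$ as $\eps\to0$.
\end{lem}

\begin{proof}
Use Lemma \ref{transfer} with all radii $h^{1/2-2\eps}$ and the windows $\pi(a_{\pm t})v$, where $t=\eps T$. For the first window, $gu_xs_ya_t$ has law $\nu+o(1)$. Suppose that this point has $d^\pm\leq h^{1/2-\eps/4}$ for some $\Sigma$. Then $g$ has $d^\pm\leq h^{1/2-3\eps}$. Moreover, $x$ is within $O(h^{1/2+\eps/4})$ of a translate of $\fs\cap\overline\fn$ determined by $g$ and $\Sigma$. For the second window, $y$ is similarly close to a translate of $\fs\cap\fn$. These are the same proper subspace of $\rr^d$, because $\fs$ is $\theta$-stable. Here $y$ is the variable $hD$. So by Lemma \ref{local}(ii) and \eqref{two proj}, the two conditional probabilities add up to at most $1+o(1)$. Summing over $\Sigma$ gives $2\mathcal M(\eps/4)\leq\mathcal M(3\eps)$. Since $\mathcal M$ is bounded and monotone, the claim follows.
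\end{proof}

From now on $o(1)$ refers to an iterated limit. We let $\lambda\to\infty$, then $\eps\to0$ (until $\eps$ is fixed), then $\tau\to\infty$, and finally we let $\FF$ exhaust the essential submanifolds.

We record two consequences of Lemma \ref{deep}. First, consider the errors of Proposition \ref{ends}(b),(c), transported for a time $|t|\leq\eta T/8$. If no full $\Sigma$ has $d^\pm\leq h^{1/2-5\eps}$, they preserve membership in $\cA^\pm$ and $\cB$, up to replacing $\tau$ by $\tau-1$. All our estimates hold for every large $\tau$. So we may pass between $\nu$ and the laws of $g_\pm a_t$, and we do so without mentioning the change in $\tau$.

Second, consider the condition that some full $\Sigma$ has
\begin{equation}\label{middle}
d^\pm\leq e^{-\tau^2}\quad\text{and}\quad|\log(d^+/d^-)|\leq\tau .
\end{equation}
An orbit segment of length $\tau^2$ satisfies it during a time $O_\FF(\tau)$. By Proposition \ref{ends}(c), it has $\nu$-probability $o(1)$. With Lemma \ref{lift} this gives
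\begin{equation}\label{cover}
\nu(\cA^+\cup\cA^-\cup\cB)\geq|\mu_{tg}|-o(1).
\end{equation}

Below, $x$ and $y$ are always restricted as in Proposition \ref{ends}(a).

\begin{lem}\label{conflict}
Fix $g$ and $|t|\leq\eta T$. Let $E=\{x:g_+a_t\in\cA^+\}$, $F_1=\{y:g_-a_t\in\cA^-\}$ and $F_2=\{y:g_-a_t\in\cB\}$. Rescale so that $t=0$, and put $r=e^{\tau/10}$. The following holds in each ball of radius $r$ in the $\fz$-variable.
\begin{itemize}
\item[(i)] For fixed $\fv$-variable, $E$ and $F_1$ are covered by $O_\FF(1)$ balls of radius $e^{-\tau}$.
\item[(ii)] $F_2$ is covered by $O_\FF(1)$ slabs of width $1/r$, independent of $y_\fv$.
\end{itemize}
Moreover, $\U(E,F_1\cup F_2)=O_\FF(1/r)$. The time reversed statements hold as well.
\end{lem}

\begin{proof}
After time $\log r$ in the contracting direction, the frames from one ball are at bounded distance from each other and still near their $\Sigma$. So $O_\FF(1)$ submanifolds occur, and we may treat one at a time.

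For (ii), the frames lie within $O(r^2e^{-\tau})$ of frames $g_0s_y$ with $g_0$ tangent and $y\in\fz$. So $y$ is within $O(r^2e^{-\tau})$ of the proper subspace $\fs\cap\fz$.

For $E$, take one of its points as origin, with coordinates $\zeta^\pm$. Translation by $u_{x'}$, with $x'\in\overline\fv$ small, adds the normal part $x'^\perp$ to $\zeta^+$. The error in both coordinates is $O(|x'||\zeta^-|)$. Translation by $u_z$, $z\in\overline\fz$, subtracts $[z,\zeta^-]$ from $\zeta^+$. Hence on $E$, and in the same way on $F_1$,
\begin{equation}\label{linear}
|h^{1/4}x_\fv^\perp-cJ_{x_\fz}\zeta|\leq Ce^{-\tau}|\zeta|,\qquad|h^{1/4}y_\fv^\perp-c'J_{y_\fz}\zeta'|\leq Ce^{-\tau}|\zeta'| ,
\end{equation}
for fixed normal vectors $\zeta,\zeta'$ and constants $|c|=|c'|\ne0$. We may assume $\zeta,\zeta'\neq0$, as tangent frames form a null set. This gives (i).

By Lemma \ref{local}(i) it suffices to estimate $\U$ for the pieces in two such balls, thickened by $1/r$ in the $\fz$-variables. For $F_2$ we work at fixed $x_\fv$ and use (i), (ii) and Lemma \ref{local}(ii).

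For $F_1$, pair \eqref{linear} with unit vectors $e\in\mathbb F\zeta$ and $e'\in\mathbb F\zeta'$, and divide by $|\zeta|$ and $|\zeta'|$. We get linear forms in $x$ and in $y$ which are $O(1/r)$ on the two pieces. Their inner product is
\[
\frac{h^{1/2}}{|\zeta||\zeta'|}\,e\cdot e'+\frac{cc'}{|\zeta||\zeta'|}\sum_{j=1}^m(e\cdot J_j\zeta)(e'\cdot J_j\zeta'),
\]
where the $J_j$ come from an orthonormal basis of $\fz$. The orthogonal projection $\mathbb F\zeta'\to\mathbb F\zeta$ intertwines irreducible modules. So the first bilinear form has $m+1$ equal singular values. The second has rank $m$ and norm $c^2$. Their sum therefore has norm at least $c^2/2$. With suitable $e,e'$, Lemma \ref{local}(ii) gives the bound.
\end{proof}

\subsection*{Comparison of the Two Ends}

Let $\delta>0$. By Lemma \ref{ratner} there are thin functions $f_i$ with $\int(1-f_i)d\mu_0\leq\delta4^{-i}$. Outside a set of $\mu_0$-measure $\delta$, the Birkhoff limit of each $f_i$ under $a_1$ is at least $1-2^{-i}$. So there are open sets $\mathcal O_n$ with $\mu_0(\mathcal O_n)\geq|\mu_0|-2\delta$, such that the orbits starting in a small neighbourhood of $\mathcal O_n$ satisfy the typicality condition on $[0,n]$. We choose $n$ large after $\FF$, and $\tau\geq10n$.

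For fixed $g$, the sets $\{x:g_+\in\mathcal O_n\}$ and $\{y:g_-\in\mathcal O_n\}$ lie in typical sets that do not depend on the $\fv$-variables. Theorem \ref{UP} applies to this pair. Lemma \ref{slabs} and Lemma \ref{conflict}(i),(ii) apply to the mixed pairs, and Lemma \ref{conflict} to the remaining one. Thus
\[
\U\big(\{g_+\in\mathcal O_n\cup\cA^+\},\ \{g_-\in\mathcal O_n\cup\cA^-\cup\cB\}\big)=o(1).
\]
By \eqref{two proj} and Proposition \ref{ends},
\begin{equation}\label{budget}
\nu(\mathcal O_n\cup\cA^+)+\nu(\mathcal O_n\cup\cA^-\cup\cB)\leq1+o(1).
\end{equation}
The left side is at least $\nu(\mathcal O_n)+\nu(\mathcal O_n\cup\cA^+\cup\cA^-\cup\cB)$. As in \eqref{cover}, this is at least $2|\mu_0|+|\mu_{tg}|-4\delta-o(1)$. Since $\alpha+|\mu_0|+|\mu_{tg}|=1$, we get $|\mu_0|\leq\alpha$. This proves Theorem \ref{second}.

\section{Proof of Theorem \ref{main}}\label{sec main}

If $\alpha$ is small, then \eqref{budget} is almost an equality. In this section we show that it cannot be. The notation $O(\alpha)$ includes terms $o(1)$, and its constant depends only on $X$. All exponents below depend only on $X$ as well.

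By Theorem \ref{second}, $|\mu_{tg}|\geq1-2\alpha$. So \eqref{cover} and \eqref{budget} give
\begin{equation}\label{tight}
\nu(\cA^+\cup\cA^-\cup\cB)\geq1-O(\alpha),\qquad\nu\big(\cA^+\cap(\cA^-\cup\cB)\big)=O(\alpha).
\end{equation}

\begin{lem}\label{shallow}
With $\nu$-probability $1-O(\alpha)$, no full $\Sigma\in\FF$ has $d^\pm\leq h^{0.3}$.
\end{lem}

\begin{proof}
Let $\Omega$ be the event that $g$ has $d^\pm\leq Ch^{1/4+\eps}$ for some full $\Sigma$. By Proposition \ref{ends}(b), it suffices to show that $\PP(\Omega)=O(\alpha)$. On $\Omega$, the point $g_+$ has $d^+=O(h^\eps)$ and $d^-=O(h^{1/2+\eps})$. By Lemma \ref{deep}, it then lies in $\cA^-$ outside an event of probability $o(1)$. Likewise $g_-\in\cA^+$. By \eqref{tight}, the event $\Omega$ contributes $O(\alpha)$ to
\[
\PP(g_+\in\cA^+)+\PP(g_-\in\cA^-\cup\cB).
\]
By Lemma \ref{conflict}, its complement contributes at most $1-\PP(\Omega)+o(1)$. By \eqref{tight}, the sum is at least $1-O(\alpha)$.
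\end{proof}

We can now fix $\eps=\frac1{100}$ in Proposition \ref{ends}. Passing between $\nu$ and $g_\pm a_t$ then costs $O(\alpha)$. Put $W=\eps_0T$, where $\eps_0$ depends only on $X$ and is so small that all multiples of $W$ below are less than $\eta T/8$. The coupling errors and the $\fv$-variables then change values of $p$ and $q$ of size $O(W)$ by $o(1)$.

\subsection*{Submanifolds Which Are Not Full}

Near the time when an orbit enters the neighbourhood of $\Sigma$, the set $\partial\Sigma$ looks curved in all directions. Long before the orbit exits, it looks flat. These two pictures are incompatible.

\begin{lem}\label{curved}
There is $k_1=k_1(X)$ with the following property. For $j\geq1$ and any $g,g'$, let
\begin{align*}
E&=\{x\in\rr^m: gu_x\text{ is near some }\Sigma\in\FF,\text{ with }|p-j|\leq4,\ q\geq k_1j/10\},\\
F&=\{y\in\rr^m: g's_y\text{ is near some non-full }\Sigma\in\FF,\text{ with }q\geq k_1j\}.
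\end{align*}
Then $\U(E,F)=O_\FF(e^{-j/2})$. The time reversed statement also holds.
\end{lem}

\begin{proof}
Put $r=e^{k_1j/10}$. Localize $F$ to a ball of radius $r$, and thicken $E$ by $1/r$. As before, $O_\FF(1)$ submanifolds occur in this ball. For each of them $d^+\leq r^{-5}$, while $\|\Ad s_y\|=O(r^2)$ for $|y|\leq 2r$. So the frames are at bounded distance from frames $g_0s_y$ with $g_0$ tangent. Such a frame is at bounded distance from $\Sigma$ only if $y$ is at bounded distance from $\fs\cap\fz$. Thus the piece of $F$ lies in $O_\FF(1)$ slabs of width one.

By Lemma \ref{local}(ii), it remains to show that $E^{+1/r}$ meets a unit segment in measure $O_\FF(e^{-j})$. Flow back by time $j$. Again $O_\FF(1)$ submanifolds occur, each with $d^-\asymp1$. Along the line, the expression \eqref{wedge} is a polynomial of degree at most some $k_0(X)$. It is $O(r^{-1/2})$ on our set. It is not identically zero, because $e^+(wu_x)\to e^-(w)\notin\partial\Sigma$ as $x\to\infty$. By compactness its norm is bounded below. So the set has measure $O(r^{-1/2k_0})$ at time $-j$, and $k_1=40k_0$ suffices.
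\end{proof}

\begin{prop}\label{nonfull}
$\nu(\cB)=O(\alpha)$.
\end{prop}

\begin{proof}
Let $\cC\subset\cB$ be the set where some non-full $\Sigma$ has $4\tau\leq p\leq W$ and $q\geq3k_1p$. We claim that $\U(\{g_+\in\cC\},\{g_-\in\cB\})=o(1)$. We may drop the $\fv$-variables. Split the first set into pieces $E_j$ according to $\lfloor p\rfloor=j$. Split the second into pieces $F_i$ according to $\lfloor q\rfloor=i$, with one last piece for $q\geq 2k_1W$. All indices are at least $\tau/2$, and the norm is at most
\[
\sum_j\U\Big(E_j,\bigcup_{i\geq k_1j}F_i\Big)+\sum_i\U\Big(\bigcup_{k_1j>i}E_j,F_i\Big).
\]
Lemma \ref{curved} bounds the terms of the first sum by $O_\FF(e^{-j/2})$. Its reversed form, applied at time $k_1i/(k_1+1)$, bounds those of the second by $O_\FF(e^{-ci})$. This proves the claim.

Together with Lemma \ref{conflict} and its reversal, the claim gives
\[
\nu(\cA^+\cup\cC)+\nu(\cA^-\cup\cB)\leq1+O(\alpha).
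\]
The set $\cC$ is counted twice, so $\nu(\cC)=O(\alpha)$ by \eqref{tight}. The same holds for the time reversal of $\cC$.

It remains to compare $\cC$ with $\cB$, and we may define the latter with $\tau^2$ in place of $\tau$. Consider first the part of $\cB$ where $p+q\leq W$. An orbit spends a fixed fraction of each such interval $[-p,q]$ in $\cC$. Apply the Vitali covering lemma on orbit segments of length $O(W)$, and use Proposition \ref{ends}(c). This shows that the part has measure $O(\alpha)$.

Let $\alpha'$ be the measure of the part where $p+q>W$. Shifting by $0$ or $\pm W/3$, we find a set of measure $\alpha'/3-o(1)$ where $p,q\geq W/4$. Let $\eps'>0$ be small. By Lemma \ref{deep} and symmetry, we may assume that $d^-\geq h^{1/2-\eps'}$ on a subset of measure $\alpha'/6-o(1)$. Let $t$ be a sufficiently small fixed multiple of $\eps'T$. Form a Markov chain whose step is $a_{-t}$ followed by the coupling with $\nu$ from Proposition \ref{ends}(c). Each state has law $\nu$. Starting in our subset, and while the chain is near $\Sigma$, each step multiplies $d^-$ by a factor in $[e^{t/3},e^{2t}]$ and preserves $d^+\leq r_0e^{-W/8}$. Within $2T/t$ steps the chain therefore crosses the range $W/100k_1\leq p\leq W/50k_1$. It spends at least $cW/t$ steps there, all in $\cC$. Hence $\nu(\cC)\geq c\,\eps_0\alpha'-o(1)$, and $\alpha'=O(\alpha)$.
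\end{proof}

Real hyperbolic space has no proper full subspaces, so in that case \eqref{tight} already finishes the proof. In general we have shown that
\begin{equation}\label{tight2}
\nu(\cA^+)+\nu(\cA^-)\geq1-O(\alpha).
\end{equation}

\subsection*{Additive Energy of Entry Points}

The remaining scenario is an orbit that leaves one full submanifold only to approach the next. The volume bound for $\U$ is then critical, as it is for a Dirac comb. We show that the entry points have no such additive structure. For a finite set $S\subset\rr^m$, let $\En_\delta(S)$ count the quadruples with $|z_1+z_2-z_3-z_4|\leq\delta$.

\begin{lem}\label{shear}
There are $k_2\geq4$ and $\kappa_0>0$, depending only on $X$, such that the following holds when $R$ is large in terms of $\Gamma$, $\FF$ and a constant $C_1$. Put $\delta=R^{-k_2}$. Let $S\subset B(0,C_1R)$ have at most $C_1$ points in each $\delta$-ball, and let $\#S\leq\mathcal N$. Assume:
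\begin{itemize}
\item[(i)] There is $g$ such that each $gu_z$, $z\in S$, has $C_1^{-1}\leq d^-\leq2r_0$ and $d^+\leq C_1\delta$ for some full $\Sigma\in\FF$.
\item[(ii)] For $R^{\kappa_0}\leq r\leq R$, any subset of $S$ with more than $\mathcal Nr^{-1/10}$ points contains two points at a distance in $[r^{1/10},r]$.
\end{itemize}
Then $\En_\delta(S)\leq\mathcal N^3R^{-\kappa_0}$.
\end{lem}

\begin{proof}
In this proof, exponents $C$ depend only on $X$. Let $j_*=1+\dim\mathrm{End}(\bigwedge^d\g)$. For a large $k=k(X)$ put $\varrho_j=R^{k^{j-j_*}}$, $0\le j\le j_*$, and $\kappa_0=k^{-j_*}$.

Suppose the conclusion fails. Round $S$ to $\delta\mathbb Z^m$. By the Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequality \cite{TV}, there is $S'\subset S$ with $\#S'\geq\mathcal N\varrho_0^{-C}$, such that $S'+S'-S'$ is covered by $\mathcal N\varrho_0^C$ balls of radius $\delta$. By (i) and the action of $u_z$ on $\zeta^\pm$, the set $S$ has boundedly many points in each unit ball. So for $r\geq1$, the set $S'$ has a $3r$-separated subset of size at least $cr^{-m}\#S'$. Hence the differences in $S'-S'$ of length at most $r$ take at most $\varrho_0^Cr^m$ values, up to $\delta$.

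Lift the points $gu_z$ to frames $w_z$ in a fixed compact set. Let $S_0$ be a fixed proportion of $S'$ for which they lie in one small ball. We construct $S_0\supset S_1\supset\dots\supset S_{j_*}$ with $\#S_j\geq\mathcal N\varrho_j^{-C}$, points $z_j\in S_{j-1}$, and linear forms $\Lambda_j$ on $\mathrm{End}(\bigwedge^d\g)$ of norm at most $R^C$, such that
\begin{equation}\label{triangular}
|\Lambda_j(w_z)|\leq R^C\delta\quad(z\in S_j),\qquad|\Lambda_j(w_{z_j})|\geq R^{-C}.
\end{equation}
For large $k_2$, the matrix $(\Lambda_i(w_{z_j}))$ is then nearly triangular and invertible. This contradicts the choice of $j_*$.

Given $S_{j-1}$, put $r=\varrho_j$. If $k$ is large, then $\#S_{j-1}>2\mathcal Nr^{-1/1000}$. By (ii), at least half of the $z\in S_{j-1}$ have a partner $z+x\in S_{j-1}$ with $r^{1/10}\leq|x|\leq r$. The frame $w_zu_x$ then satisfies (i) for some $\Sigma$. This $\Sigma$ passes within $O(\log r)$ of the origin, so there are at most $r^C$ choices for it. Let $S_j$ be a largest class with the same $\Sigma$ and, up to $\delta$, the same $x$. The map
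\[
w\mapsto\Ad(wu_x)\omega_\fn\wedge\omega_\Sigma\qquad(|\omega_\Sigma|=1)
\]
is linear in $\Ad w\in\mathrm{End}(\bigwedge^d\g)$, and by \eqref{wedge} it is $O(R^C\delta)$ on $S_j$.

For $z\in S_j$, the lower bound on $d^-$ means that $\partial\Sigma$ consists of points $e^+(w_zu_xu_{x'})$ with $x'$ bounded. For any $w$ in our compact set, $e^+(wu_xu_{x'})$ is within $O(|x|^{-1/2})$ of $e^-(w)$. So $\partial\Sigma$ has diameter $O(r^{-1/20})$.

By (ii), $S_{j-1}$ contains two points at a distance in $[1,r^{1/100}]$. By Lemma \ref{separation}, their backward endpoints are at least $cr^{-1/100}$ apart. For one of them, which we call $z_j$, the point $e^+(w_{z_j}u_x)$ is thus at distance at least $cr^{-1/100}$ from $\partial\Sigma$. Move $\Sigma$ to one of finitely many standard positions by an element of norm at most $R^C$, and apply the {\L}ojasiewicz inequality to \eqref{wedge}. It shows that some coordinate $\Lambda_j$ of our map satisfies \eqref{triangular}.
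\end{proof}

\subsection*{Full Submanifolds}

Let $\dep(g)$ be the maximum of $\min(p,q)$ over the full $\Sigma\in\FF$ near $g$, and $0$ if there are none. Along an orbit, $\dep$ is the upper envelope of tent functions with slopes $\pm1$.

\begin{lem}\label{entry}
$\PP(\dep(g_+)\leq W/10)\geq c-O(\alpha)$, with $c=c(X)>0$.
\end{lem}

\begin{proof}
Put $t=W/200$. Suppose that $\dep(g)\geq10t$ and that $ga_{\pm t/4}\notin\cA^+\cap\cA^-$. We claim that $\dep(ga_{\pm2t})\leq\dep(g)-t$ for one of the signs. By symmetry, assume that the highest tent has $q\leq p$. Then $ga_{t/4}\in\cA^-$. A tent higher than $\dep(g)-t$ at time $2t$ would have $q>\dep(g)+t$, and hence $p\leq\dep(g)$. It would put $ga_{t/4}$ in $\cA^+$, which proves the claim.

By \eqref{tight} and Proposition \ref{ends}(c), it follows that
\[
\nu(\dep\leq r)\leq3\nu(\dep\leq r-t/2)+O(\alpha)\qquad(11t\leq r\leq0.6T).
\]
By Lemma \ref{shallow}, $\nu(\dep\leq0.6T)\geq1-O(\alpha)$. Now iterate $O(1/\eps_0)$ times.
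\end{proof}

Choose $\tau'$ very large in terms of $\tau$, $\Gamma$ and $\FF$, and independent of $\lambda$. Call a point \emph{regular} if it is not in $\cA^+\cap\cA^-$, has $\dep\geq\tau'$, and has a highest tent with $|p-q|\geq2\tau'$. A regular point lies in exactly one of $\cA^\pm$. In the case of $\cA^+$, the depth rises during the next $\tau'$ units of time. In the case of $\cA^-$, it has fallen during the last $\tau'$ units. Use \eqref{middle} with $\tau'$, together with \eqref{tight} and Proposition \ref{nonfull}. They show that $g_+a_t$ is regular with probability $1-O(\alpha)$, for each $|t|\leq W$.

The \emph{grid times} are the multiples of $\tau$ in $[-W,W]$. Let $m_+(x)$ be the fraction of them with $g_+a_t\in\cA^+$, and $m_-(y)$ the fraction with $g_-a_t\in\cA^-$. Put $\kappa=\kappa_0/(60k_2)$. Let $E_*$ be the set of $x$ for which $\dep(g_+)\leq W/10$ and at most $\kappa W/(1000\tau)$ grid times are irregular. By \eqref{tight2}, Lemma \ref{entry} and Markov's inequality,
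\begin{equation}\label{lower}
\EE(m_++m_-)\geq1-O(\alpha),\qquad\PP(x\in E_*)\geq c-O(\alpha).
\end{equation}

\begin{lem}\label{windows}
For $x\in E_*$ there are disjoint intervals $[t-\ell/k_2,t+\ell]\subset[-W,W]$, with $t$ and both endpoints on the grid, $\ell\geq\tau'/2$ and $\sum\ell\geq W/100$, such that:
\begin{itemize}
\item[(i)] At time $t$, some full $\Sigma$ has $e^{-\tau}r_0\leq d^-\leq r_0$ and $d^+\leq e^{\tau-\ell}$.
\item[(ii)] For $\kappa_0\ell/k_2\leq\ell'\leq\ell/k_2$, at most two thirds of the grid times in $[t-\ell',t]$ belong to $\cA^+$.
\end{itemize}
\end{lem}

\begin{proof}
On $[0,W/2]$ the depth falls during a time at most $0.3W$. So there are at least $W/(6\tau)$ regular grid times of type $\cA^+$ in $[0,W/2]$. Take the maximal intervals $[t,t+\ell]$ of rising depth that contain them, cut off at $W$. They have $t\geq-W/10$, $\ell\geq\tau'$ and total length at least $W/6$. By the Vitali lemma, select some of them with disjoint enlargements $[t-\ell/2,t+\ell]$ and $\sum\ell\geq W/30$. Discard those whose enlargement contains more than $\kappa\ell/(4\tau)$ irregular grid times. This leaves $\sum\ell\geq W/50$.

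The depth at the left endpoint $t$ is now at most $\kappa\ell$. Otherwise the tent falling at time $t$ would put the orbit in $\cA^-$ during $[t+\tau,t+\kappa\ell-2\tau]$, and all these times would be irregular. So the rising tent starts at most $\kappa\ell$ before $t$. Replace $t$ by the first grid time after this start. Then (i) holds, and the depth at time $t$ is at most $3\kappa\ell$. On $[t-\ell',t]$ the depth therefore rises during a time at most $(\ell'+3\kappa\ell)/2$. With the bound on irregular times, this gives (ii). Finally, shorten $\ell$ by $O(k_2\tau)$ to place the endpoints on the grid.
\end{proof}

\begin{prop}\label{gain}
There is $c_3=c_3(X)>0$ with $\EE(m_++m_-)+c_3\PP(x\in E_*)\leq1+o(1)$.
\end{prop}

\begin{proof}
We prove this conditionally on $(g,\psi)$. If $E_*$ is empty, we average Lemma \ref{conflict} and \eqref{two proj} over the grid times. So assume that $E_*\ne\emptyset$. Then $d^++d^-\geq h^{10\eta}$ for all full $\Sigma$, at all points $g_+a_t$ with $x$ in the box and $|t|\leq W$. Indeed, otherwise every $x$ in the box would have $\dep(g_+)>W$. Since $\eps=100\eta$, the variable $x_\fv$ is negligible in the conditions defining $\cA^+$ and in Lemma \ref{windows}(i).

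The \emph{pattern} of $x$ consists of its set of grid times in $\cA^+$ and, if $x\in E_*$, of the intervals from Lemma \ref{windows}. The pattern of $y$ is its set of grid times in $\cA^-$. There are $C^{W/\tau}=e^{o(W)}$ patterns. Let $E\subset\rr^m$ be the projection of the set of $x$ with a given pattern. Let $F\subset\rr^m$ be the set of $y_\fz$ with a given pattern, for fixed $y_\fv$. By Lemma \ref{local}(i), we may restrict both sets to cubes of side $e^W$ and thicken them by $e^{-W}$.

We count cubes from side $e^W$ down to side $e^{-W}$, in steps of ratio $e^\tau$. At a grid time in the pattern, Lemma \ref{conflict}(i) allows $O_\FF(1)$ subcubes. At the other times there are $O(e^{m\tau})$. So $E$ and $F$ are covered by at most
\[
\mathcal N_E=e^{2mW(1-m_+)+o(W)},\qquad\mathcal N_F=e^{2mW(1-m_-)+o(W)}
\]
cubes of side $e^{-W}$.

Let $\En(E)$ be the number of quadruples of cubes of $E$ with $x_1+x_2-x_3-x_4=O(e^{-W})$. We count these in the same steps. At each step the number of extensions of a quadruple is at most a constant times the third power of the bound for one cube.

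Each interval from Lemma \ref{windows} we treat as a single step. Rescale to time $t$ and put $R=e^{\ell/k_2}$. Let $\mathcal N$ be the product of the bounds over the interval. Let $S$ contain one point from each final subcube of one initial cube. Lemma \ref{windows}(i) gives hypothesis (i) of Lemma \ref{shear}. By Lemma \ref{windows}(ii), the steps between the scales $r$ and $r^{1/10}$ contribute a factor at least $r^{1/5}$ to $\mathcal N$. A subset with no distance in $[r^{1/10},r]$ loses this factor, up to a constant. So hypothesis (ii) holds too. The mixed energy of four sets is at most a constant times the geometric mean of their energies. Hence the number of extensions is $O(\mathcal N^3R^{-\kappa_0})$. Altogether,
\[
\En(E)\leq\mathcal N_E^3\exp\big(-cW1_{E_*}+o(W)\big),\qquad c=\kappa_0/(100k_2),
\]
where $1_{E_*}$ indicates whether the pattern comes from $E_*$.

Let $f$ be supported in $E$, and let $f_Q$ be its restrictions to the smallest cubes. Then
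\[
\|\hat f\|_4^4\leq Ce^{-mW}\sum\|f_{Q_1}\|\|f_{Q_2}\|\|f_{Q_3}\|\|f_{Q_4}\|\leq W^Ce^{-mW}\En(E)^{1/3}\|f\|^4,
\]
where the sum is over the quadruples just counted. For the second inequality, split $f$ according to the dyadic size of $\|f_Q\|$. A set of $j$ cubes has at most $\min(Cj^3,\En(E))\leq Cj^2\En(E)^{1/3}$ quadruples. Since $\|1_F\hat f\|^4\leq|F|\,\|\hat f\|_4^4$, we obtain
\[
\U(E,F)^4\leq\exp\big(2mW(1-m_+-m_--c_31_{E_*})+o(W)\big),\qquad c_3=c/6m .
\]

Sum over the patterns. For each $\delta>0$, and uniformly in $r\in\rr$,
\[
\U\big(\{m_++c_31_{E_*}\geq r+\delta\},\ \{m_-\geq1-r\}\big)=o(1).
\]
By \eqref{two proj}, $\PP(m_++c_31_{E_*}\geq r+\delta)\leq\PP(1-m_->r)+o(1)$. Integrate over $0\leq r\leq1+c_3$ and let $\delta\to0$.
\end{proof}

Proposition \ref{gain} and \eqref{lower} give $c_3(c-O(\alpha))\leq O(\alpha)$. All constants here depend only on $X$, and the terms $o(1)$ vanish in the limit. Hence $\alpha\geq c_X>0$, and Theorem \ref{main} is proved.

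\end{document}
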